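# The energy-critical heat flow near the ground state in all dimensions, and quantization of type II blow-up rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** Collot, Merle and Raphaël classified the energy-critical heat flow near the ground state for $d\ge7$. We prove a trichotomy for every $d\ge3$, in the energy space and without symmetry. A $C^1$ hypersurface separates dissipation from type I blow-up, and solutions on it resolve into one bubble. For $d=6$ these solutions are global and we find the law of their scale. For $d=3,4,5$ we prove the sharp upper bound on the scale of any one-bubble blow-up, and we prove that every radial one-bubble blow-up has a quantized rate. The main tool is an almost monotone frequency function in the presence of a bubble.

## 1. Introduction

Let $d\ge3$, $\alpha=\frac{d-2}2$, $p=\frac{d+2}{d-2}$ and $f(u)=|u|^{p-1}u$. We consider
$$u_t=\Delta u+f(u),\qquad u(0)=u_0\in\dot H^1(\mathbb R^d),$$
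with maximal existence time $T$. The energy and the ground state are
$$E(u)=\int\frac{|\nabla u|^2}2-\frac{|u|^{p+1}}{p+1},\qquad Q(x)=\Big(1+\frac{|x|^2}{d(d-2)}\Big)^{-\alpha}.$$
Write $\|v\|=\|\nabla v\|_{L^2}$ and $v_{\lambda,z}=\lambda^{-\alpha}v((\cdot-z)/\lambda)$. The operator $H=-\Delta-f'(Q)$ has one negative eigenvalue $-e_0$, with eigenfunction $Y>0$, $\|Y\|_2=1$. The symbol $\perp$ refers to the $L^2$ pairing $\langle\cdot,\cdot\rangle$.

A solution *dissipates* if $T=\infty$ and $\|u(t)\|+\|u(t)\|_\infty\to0$. It has *type I blow-up* if $T<\infty$ and $\|u(t)\|_\infty\approx(T-t)^{-\alpha/2}$ near $T$. It is a *one-bubble blow-up* if $T<\infty$ and, for some $u^*\in\dot H^1$ and $z_*\in\mathbb R^d$,
$$\|u(t)-Q_{\lambda(t),z(t)}-u^*\|\to0,\qquad \lambda(t)+|z(t)-z_*|=o(\sqrt{T-t})\quad(t\to T).\tag{1.1}$$
Such a blow-up is of type II, since $\|u\|_\infty\gtrsim\lambda^{-\alpha}$.

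### Previous results

- For $d\ge7$, Collot, Merle and Raphaël [CMR1] proved that data $\dot H^1$-close to $Q$ dissipate, have type I blow-up, or converge to some $Q_{\lambda,z}$. They named the case $3\le d\le6$ as the main open problem.
- Harada [H2] proved the same trichotomy for $d=6$ under the additional assumption $u_0\in L^2$.
- For radial $\dot H^1$-bounded solutions, Aryan [A] proved soliton resolution. The scales were classified by K. Kim and Merle [KM1] for $d\ge7$, and by Jeong and T. Kim [JK] for $d=6$. Non-radial multi-bubbles in $d\ge7$ are studied in [KM2].
- For $d=3,4,5$, T. Kim [K] showed that a radial $\dot H^1$-bounded blow-up has exactly one bubble. He left the law of its scale open.
- Filippas, Herrero and Velázquez [FHV] formally predicted a discrete family of type II rates. The expected scales are, for integers $k\ge1$,
$$R_k(\tau)=\tau^{2k}\quad(d=3,5),\qquad R_k(\tau)=\tau^k|\log\tau|^{-\frac{2k}{2k-1}}\quad(d=4),$$
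where $\tau=T-t$. Examples were constructed for $d=3$ in [dPMWZZ], for $d=4$ in [S, LSW], and for $d=5$ in [dPMW, H1]. They include the rate $R_1$ in each dimension.
- Nonnegative type II blow-up was excluded for radial solutions in [MM], and for $d\ge7$ in [WW].

### New results

**Theorem A.** *Let $d\ge3$. There are $\eta>0$ and a $C^1$ function $b_*:\{v\in\dot H^1:v\perp Y,\ \|v\|<\eta\}\to(-\eta,\eta)$, with $b_*(0)=0$ and $b_*'(0)=0$, such that the following holds. Let $u_0=Q+bY+v$ with $|b|<\eta$, $v\perp Y$, $\|v\|<\eta$.*

1. *If $b<b_*(v)$, then $u$ dissipates.*
2. *If $b>b_*(v)$, then $u$ has type I blow-up.*
3. *If $b=b_*(v)$, then $u(t)=Q_{\lambda(t),z(t)}+g(t)$ with $\sup_{t<T}\|g(t)\|\lesssim\|u_0-Q\|$. Moreover:*
   - *(a) If $T=\infty$, then $\|g(t)\|\to0$ and $\lambda+|z|=o(\sqrt t)$.*
   - *(b) If $T<\infty$, then $u$ is a one-bubble blow-up, $d\le5$, and $u_0$ changes sign.*
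   - *(c) If $d=6$, there is $\ell\in(0,\infty)$ such that, as $t\to\infty$,*
$$\lambda(t)=(\ell+o(1))\exp\Big(\frac54\int_1^t(e^{s\Delta}u_0)(0)\,ds\Big).$$

For $d\ge7$, case 3 is the soliton regime of [CMR1]. For radial data, (c) agrees with the law in [JK]. The next theorem describes case (b). It does not require $u^*$ to be small.

**Theorem B.** *Let $d\in\{3,4,5\}$ and let $u$ be any one-bubble blow-up.*

1. *The ratio $\lambda(t)/R_1(T-t)$ converges to a limit in $[0,\infty)$.*
2. *If $u$ is radial, there are an integer $k\ge1$ and $\ell\in(0,\infty)$ such that $\lambda(t)/R_k(T-t)\to\ell$.*
3. *The function $u(t)$ changes sign for every $t<T$.*

The preprint [K] proves that for $d=3,4,5$, every radial solution with $T<\infty$ and $\sup_{t<T}\|u(t)\|<\infty$ satisfies (1.1), up to sign, with $z=0$. Combining it with Theorem B gives a statement for large data. This is the only place where a theorem of [K] is used.

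**Corollary C.** *For $d=3,4,5$, every radial $\dot H^1$-bounded solution that blows up in finite time has scale $\lambda(t)\sim\ell R_k(T-t)$ for some $k\ge1$ and $\ell>0$.*

We do not determine the law of $\lambda$ for global solutions when $d\le5$. Nor do we classify the non-radial rates when the limit in Theorem B(1) is zero.

**Sources of ideas.** Controlling the remainder in $\dot H^2$ by the dissipation comes from [CMR1]. Obtaining the hypersurface as a threshold is in the spirit of [KNS]. We use the weighted energy of Giga and Kohn [GK], a frequency quotient of Almgren–Poon type [P], and a variant of the Friedman–McLeod argument [FM]. Our normalization of the scaling direction is the one used in [K, JK]. The key new estimate is Proposition 5.4, a Łojasiewicz-type inequality with the sharp constant.

## 2. Preliminaries

Let $\Lambda=\alpha+x\cdot\nabla$, whose $L^2$ adjoint is $-\Lambda-2$. Let $\mathcal M=\{Q_{\lambda,z}\}$ and $c_0=\int Q^p$. Fix a smooth radial cutoff $0\le\chi\le1$, equal to $1$ on $B_1$ and supported in $B_2$, and put $\chi_r=\chi(\cdot/r)$. For $W\in\mathcal M$ write
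$$\Delta(W+g)+f(W+g)=-H_Wg+\mathcal N(g),\qquad H_W=-\Delta-f'(W).$$
We also use
$$\psi_\lambda=\lambda^{2-d}(\Lambda Q)(\cdot/\lambda)=\alpha\frac{\lambda^2-s}{(\lambda^2+s)^{d/2}},\qquad s=\frac{|x|^2}{d(d-2)}.$$
This makes sense at $\lambda=0$, where $\Delta\psi_0=\alpha c_0\delta_{x=0}$.

We use the following known facts.

**(F1) Cauchy theory** (see [BC, CMR1]). One has
$$\|f(v)\|_2\lesssim\|v\|^{p-1}\|\Delta v\|_2.\tag{2.1}$$
Contraction in $L^{2p}_{t,x}$ gives a unique maximal solution, with $u_t,\Delta u\in L^2_{\rm loc}([0,T);L^2)$ and $\frac d{dt}E(u)=-\|u_t\|_2^2$. If $u\in L^{2p}((0,T)\times\mathbb R^d)$, then $T=\infty$ and $u$ dissipates. This holds for small data.

The flow $\Phi_t$ is $C^1$ on its open domain in $\dot H^1$, and locally Lipschitz uniformly on compact time intervals. For $t>0$ solutions are classical and $\Phi_t$ is continuous into $W^{3,\infty}$. In particular, the set $\mathcal S_-$ of dissipating data is open.

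**(F2) Stability of type I blow-up** [CMR2]. For $d\ge3$, the set of data with type I blow-up is open in $W^{3,\infty}$. By (F1), the set $\mathcal S_+$ of such data in $\dot H^1$ is open.

**(F3) Spectrum.** The function $Y$ is radially decreasing and decays exponentially. We have $H\ge0$ on $Y^\perp$, and the kernel of $H$ in $\dot H^1$ is spanned by $\Lambda Q,\partial_1Q,\dots,\partial_dQ$. Fix $\xi_0,\dots,\xi_d\in C_c^\infty$ dual to this basis. Then
$$\langle Hg,g\rangle\ge c\|g\|^2-C\langle g,Y\rangle^2-C\sum_i\langle g,\xi_i\rangle^2.\tag{2.2}$$

**(F4) Modulation.** Each $U$ close to $\mathcal M$ has a unique decomposition $U=Q_{\lambda,z}+g$ with $g$ small and $g\perp(\xi_i)_{\lambda,z}$. The parameters depend smoothly on $U$, and $\|g\|\approx\operatorname{dist}(U,\mathcal M)$.

**(F5) $\varepsilon$-regularity.** If $u$ is a classical solution on $[-1,0]\times B_1$ and $\sup_t\|u(t)\|_{L^{p+1}(B_1)}$ is small, then $|u(0,0)|\lesssim\sup_t\|u(t)\|_{L^2(B_1)}$. This is Moser iteration. The potential $|u|^{p-1}$ is small in $L^\infty_tL^{d/2}_x$, and after finitely many steps it is subcritical.

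For a decomposition as in (F4), set
$$[g]=\|\Delta g\|_2+\lambda^{-2}\big\|\langle(x-z)/\lambda\rangle^{-9/4}g\big\|_2,\qquad\langle x\rangle=(1+|x|^2)^{1/2}.$$

**Lemma 2.1.** *Let $U=W+g$, $W=Q_{\lambda,z}$, be as in (F4), with $\|g\|$ small and $\Delta U\in L^2$. Then*
$$[g]\lesssim\|\Delta U+f(U)\|_2.$$
*Along a curve of such functions with $U_t\in L^2$,*
$$|\lambda_t|+|z_t|\lesssim\|U_t\|_2,\qquad\Big|\frac d{dt}\|g\|^2\Big|\lesssim[g]\,\|U_t\|_2.$$

*Proof.* By symmetry take $W=Q$. First,
$$[g]\lesssim\|\Delta g\|_2+\|g\|_{L^2(B_1)}.\tag{2.3}$$
For $d\ge5$ this is Rellich's inequality. For $d=3,4$, combine $\||x|^{-1}\nabla g\|_2\lesssim\|\Delta g\|_2$ with the Hardy inequality
$$\int_{|x|>1}|x|^{-9/2}g^2\lesssim\int_{|x|>1}|x|^{-5/2}|\nabla g|^2+\int_{|x|=1}g^2,$$
which holds because $9/2>d$.

Next, $[g]\lesssim\|Hg\|_2$. Otherwise there are $g_j\perp\xi_i$ with $[g_j]=1$ and $Hg_j\to0$ in $L^2$. Pass to a limit $g_\infty$ in $L^2_{\rm loc}$. Since $f'(Q)\lesssim\langle x\rangle^{-4}$, both $f'(Q)g_j$ and $\Delta g_j$ converge in $L^2$. So $g_\infty\neq0$ by (2.3). Also $Hg_\infty=0$ and $|x|^{-1}\nabla g_\infty\in L^2$.

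On spherical harmonics of degree $0$ and $1$, the solutions regular at the origin are multiples of $\Lambda Q$ and $Q'$. In degree $l\ge2$ the regular solution does not decay, by (F3), so it grows like $r^l$ and is excluded. Thus $g_\infty$ lies in the kernel described in (F3). Orthogonality gives $g_\infty=0$, a contradiction.

For every $\theta>0$ we have $|\mathcal N(g)|\le\theta Q^{p-1}|g|+C_\theta|g|^p$. By (2.1), $\|\mathcal N(g)\|_2=o(1)[g]$ as $\|g\|\to0$. This proves the first claim.

The bound on $\lambda_t,z_t$ follows by differentiating the orthogonality conditions. Finally,
$$\tfrac12\tfrac d{dt}\|g\|^2=-\langle\Delta g,U_t\rangle-\langle g,f'(W)W_t\rangle.$$
Here $|f'(W)W_t|\lesssim\|U_t\|_2\lambda^{-1}W^p$ and $\int W^p|g|\lesssim\lambda[g]$. ∎

## 3. The threshold hypersurface

Let $a(v)=\langle v,Y\rangle$, and define $a_{\lambda,z}$ by $a_{\lambda,z}(v_{\lambda,z})=a(v)$. By (2.2) we can fix $0<\kappa\le\frac14\min(1,\|Y\|^{-1})$ such that, for small $g$ as in (F4),
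$$|a_{\lambda,z}(g)|\le\kappa\|g\|\quad\Longrightarrow\quad E(Q_{\lambda,z}+g)-E(Q)\ge c\|g\|^2.\tag{3.1}$$

**Lemma 3.1.** *There are $t_*,\delta>0$, with $\mu:=e^{e_0t_*}\ge4$, such that the following holds. Let $u^1,u^2$ lie within distance $\delta$ of $Q$, and let $a'$ be a linear functional within distance $\delta$ of $a$. Put $v=u^2-u^1$ and $v'=\Phi_{t_*}u^2-\Phi_{t_*}u^1$.*

- *(i) If $v\neq0$ and $|a(v)|\ge\kappa\|v\|$, then $|a'(v')|\ge\kappa\|v'\|$ and $a'(v')/a(v)\ge\mu/2$.*
- *(ii) If $|a'(v')|\le\kappa\|v'\|$, then $\|v'\|\le\frac\mu4\|v\|$.*

*Proof.* For $v\perp Y$, the function $v(t)=e^{-tH}v$ satisfies
$$\langle Hv(t),v(t)\rangle+2\int_0^t\|v_s\|_2^2\,ds=\langle Hv,v\rangle.$$
The first term is nonnegative. Hence $|\langle v(t),\xi_i\rangle|\lesssim(1+\sqrt t)\|v\|$, and (2.2) gives $\|v(t)\|\lesssim(1+\sqrt t)\|v\|$.

The derivative of $\Phi_{t_*}$ at $Q$ is $e^{-t_*H}$. Given a small $\gamma>0$, we may therefore take $t_*$ large and then $\delta$ small so that $a'(Y)\ge\frac34$ and
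$$v'=\mu a(v)Y+r,\qquad\|r\|\le\gamma\mu\|v\|.$$
In case (i), this gives $a'(v')/a(v)\ge\mu/2$ and $\kappa\|v'\|\le(\frac14+\gamma)\mu|a(v)|$. In case (ii), it gives $\frac34|a(v)|\le\frac14|a(v)|+C\gamma\|v\|$, so $\|v'\|\lesssim\gamma\mu\|v\|$. ∎

**Lemma 3.2.** *There is $\delta_1>0$ such that $0<\|u_0-Q\|\le\delta_1$ and $\pm a(u_0-Q)\ge\kappa\|u_0-Q\|$ imply $u_0\in\mathcal S_\pm$.*

*Proof.* **The exit states converge.** Fix a small $\theta>0$. Let $t_e$ be the first time at which $\pm a(u(t)-Q)=\theta$. Iterating Lemma 3.1(i) with $u^1=Q$ shows that $t_e$ exists and that
$$\|u(t)-Q\|\le C\theta(\mu/2)^{-(t_e-t)/t_*}\le\delta\qquad(0\le t\le t_e).$$
Also $t_e\to\infty$ as $u_0\to Q$.

Take two such solutions $u,\tilde u$ with the same sign. Put $v_j=u(t_e-jt_*)-\tilde u(\tilde t_e-jt_*)$ for $0\le j\le l:=\lfloor\min(t_e,\tilde t_e)/t_*\rfloor$. Since $a(v_0)=0$, part (i) forces $|a(v_j)|\le\kappa\|v_j\|$ for all $j$. Part (ii) then gives $\|v_0\|\le(\mu/4)^l\|v_l\|\lesssim2^{-l}$.

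So $u(t_e)$ converges to a limit $U^\pm$ as $u_0\to Q$. Since $\mathcal S_\pm$ are open, it suffices to prove $U^\pm\in\mathcal S_\pm$.

To identify the limits, take $u_0=Q\pm bY$ with $b\downarrow0$. Then $u_0>0$ and $\Delta u_0+f(u_0)=\pm be_0Y+O(b^2Y)$. By the maximum principle and passage to the limit, the solutions $u^\pm$ with data $U^\pm$ satisfy
$$\pm u_t^\pm\ge0,\qquad0\le u^-\le Q\le u^+,$$
and $u^+$ is radially nonincreasing.

**$u^-$ dissipates.** It is global by (F1), and bounded in $\dot H^1$ because its energy decreases. It decreases in $L^{p+1}$ to a stationary solution whose $L^{p+1}$ norm is smaller than that of $Q$. By the sharp Sobolev inequality this limit is $0$. For large $t$, therefore,
$$\tfrac12\tfrac d{dt}\|u^-\|^2\le-\big(1-C\|u^-\|_{p+1}^{p-1}\big)\|\Delta u^-\|_2^2\le-\tfrac12\|\Delta u^-\|_2^2.$$
By (2.1), $u^-\in L^{2p}_{t,x}$, so it dissipates.

**$u=u^+$ has type I blow-up.** Let $A(t)=a(u(t)-Q)$. By convexity and Jensen's inequality,
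$$A'=e_0A+\langle\mathcal N(u-Q),Y\rangle\ge\max(e_0A,\,cA^p-C).$$
Since $A(0)=\theta$, we get $T<\infty$.

The function $u_t\ge0$ is a nontrivial supersolution of the heat equation. Hence $u_t(t,x)\ge ce^{-2|x|^2/T}$ for $T/2\le t<T$. Choose $T/2\le t_0<T<T_1$ with $\frac{p-1}{4(T_1-t_0)}\ge\frac2T$. The function
$$\phi=(T_1-t)^{-d/2}e^{|x|^2/4(T_1-t)}$$
solves the heat equation. Since $G=u^p\phi^{1-p}$ is jointly convex in $(u,\phi)$, we have $(\partial_t-\Delta)G\le f'(u)G$.

For small $c>0$, $u_t\ge cG$ at time $t_0$. By the maximum principle this persists on $[t_0,T)$. At $x=0$ it gives $u_t\gtrsim u^p$, so $\|u(t)\|_\infty=u(t,0)\lesssim(T-t)^{-1/(p-1)}$. The reverse inequality holds for every blow-up, by comparison with the ODE. ∎

Call a solution *trapped* if the decomposition (F4) holds on $[0,T)$ with $|a_{\lambda,z}(g)|\le\kappa\|g\|$. Let $u_0$ be close to $Q$. As long as this inequality holds, (3.1) and the decay of the energy give
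$$\|g(t)\|^2+\int_0^t\|u_s\|_2^2\,ds\lesssim\|u_0-Q\|^2.\tag{3.2}$$
If it ever fails, then by continuity it fails at a time when $\|g\|\le\delta_1$, and Lemma 3.2 applies after rescaling. Thus **either $u$ is trapped or $u_0\in\mathcal S_+\cup\mathcal S_-$.**

**Proposition 3.3.** *A trapped solution with $T=\infty$ satisfies Theorem A(3a). A trapped solution with $T<\infty$ satisfies (1.1). In particular, its datum is not in $\mathcal S_+\cup\mathcal S_-$.*

*Proof.* Let $D=\|u_t\|_2\in L^2(0,T)$. Lemma 2.1 shows that $[g]+|\lambda_t|+|z_t|\lesssim D$ and that $\|g(t)\|$ has a limit as $t\to T$. For $v\in\dot H^1$ with $u-v\in L^2$,
$$\big|\langle\nabla g,\nabla(g-v)\rangle\big|=\big|\langle\Delta g,u-v\rangle+\langle g,Q_{\lambda,z}^p\rangle\big|\lesssim D\,(\|u-v\|_2+\lambda).\tag{3.3}$$

Suppose $T=\infty$. Then $\lambda+|z|+\|u-u_0\|_2=o(\sqrt t)$. Choose $t_j\to\infty$ with $\sqrt{t_j}D(t_j)\to0$. Since $\Delta g(t_j)\to0$ in $L^2$, we have $g(t_j)\rightharpoonup0$. Now (3.3) with $v=u_0$ gives $\|g(t_j)\|\to0$, and so $\|g(t)\|\to0$.

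Suppose $T<\infty$. Then $\lambda$ and $z$ converge. The limit of $\lambda$ is $0$, since otherwise $\Delta u\in L^2_{t,x}$, contradicting (F1). Also $u(t)\rightharpoonup u^*$ for some $u^*$, and
$$\lambda+|z-z_*|+\|u-u^*\|_2\lesssim\int_t^TD=o(\sqrt{T-t}).$$
Thus $g(t)\rightharpoonup u^*$. Apply (3.3) with $v=u^*$ along times where $\sqrt{T-t}\,D\to0$. It gives $\lim\|g(t)\|=\|u^*\|$, so the convergence is strong. ∎

**The trapped set is a graph.** Let $\Sigma$ be the set of trapped data in the box of Theorem A. By Lemma 3.2, $Q\pm\frac\eta2Y+v\in\mathcal S_\pm$. The sets $\mathcal S_\pm$ are open and disjoint, so each segment $b\mapsto Q+bY+v$ meets $\Sigma$. Fix $C_0$ such that $\|u_0-Q\|$ and $\sup_t\|g(t)\|$ are at most $C_0\eta$ on $\Sigma$.

*Claim.* Let $u^1,u^2$ have data in $\Sigma$. Suppose that at some time $\|u^1-Q_{\lambda,z}\|\le2C_0\eta$ and $\|u^2-u^1\|\le\sqrt\eta$. If $\eta$ is small, then at that time $|a_{\lambda,z}(u^2-u^1)|\le\kappa\|u^2-u^1\|$.

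To see this, define a *step* as follows: advance time by $\lambda^2t_*$, and replace $(\lambda,z)$ by the modulation parameters of $u^1$ at the new time. A step changes $Q_{\lambda,z}$ by $O(\eta)$. So Lemma 3.1 applies after rescaling, with $a'$ the new functional.

If the claim failed, part (i) would lead, after finitely many steps, to
$$\sqrt\eta<\|u^2-u^1\|\lesssim\sqrt\eta,\qquad|a_{\lambda,z}(u^2-u^1)|\ge\kappa\sqrt\eta.$$
But both solutions are trapped, so $u^2-u^1=W'-Q_{\lambda,z}+O(\eta)$ with $W'\in\mathcal M$. The functional $a_{\lambda,z}$ vanishes on the tangent space of $\mathcal M$ at $Q_{\lambda,z}$. Hence $|a_{\lambda,z}(u^2-u^1)|\lesssim\eta$, a contradiction.

At time $0$, the claim shows that $\Sigma$ is the graph of a Lipschitz function $b_*$, with $b_*(0)=0$. Parts 1 and 2 of Theorem A follow by connectedness.

**The graph is $C^1$.** Fix $u_0\in\Sigma$. Perform steps along its solution, starting from $(t,\lambda,z)=(0,1,0)$. This gives times $t_j$ and functionals $a_j$. Let $\ell_j=a_j\circ\Phi_{t_j}'(u_0)$. Lemma 3.1(i), applied to $u_0$ and $u_0+bY$ with $b\to0$, gives $\ell_j(Y)\ge(\mu/2)^j$.

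Fix $j$, and let $u_0^i=Q+b_*(v^i)Y+v^i$, $i=1,2$, be close enough to $u_0$. The claim and Lemma 3.1(ii) give $\|u^2(t_j)-u^1(t_j)\|\le(\mu/4)^j\|u_0^2-u_0^1\|$. Since $\Phi_{t_j}$ is $C^1$, we get, in a neighbourhood depending on $j$,
$$\Big|b_*(v^2)-b_*(v^1)+\frac{\ell_j(v^2-v^1)}{\ell_j(Y)}\Big|\le C2^{-j}\|v^2-v^1\|.$$
So the functionals $\ell_j/\ell_j(Y)$ converge on $Y^\perp$, and $b_*$ is strictly differentiable at every point. It is therefore $C^1$. At $u_0=Q$ we have $\ell_j=\mu^ja$, so $b_*'(0)=0$.

## 4. Dimension six

Let $d=6$ and let $u=W+g$, $W=Q_{\lambda,z}$, be trapped. We prove $T=\infty$ and Theorem A(3c).

Put $r=|x-z(t)|$ and $\psi=\psi_\lambda(\cdot-z)$. With $D=\|u_t\|_2$, we have $\|r^{-2}g\|_2\lesssim D$ and
$$g_t-\Delta g=-W_t+f'(W)g+\mathcal N(g),\qquad|\mathcal N(g)|\lesssim g^2.$$

Fix $t_0<t_1<T$. Let $D^*$ be the Hardy–Littlewood maximal function of $D\mathbf 1_{[t_0,t_1]}$. For $t_0\le t\le s\le t_1$,
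$$|\lambda(s)-\lambda(t)|+|z(s)-z(t)|\lesssim\min\big(\sqrt{s-t},\,(s-t)D^*(t)\big).\tag{4.1}$$
In particular $s-t+\lambda(s)^2\approx s-t+\lambda(t)^2$.

Let $K_s$ be the heat kernel, so that $\psi_0=-2c_0\int_0^\infty K_s\,ds$. Define $Z=Z^a+Z^b$ by
$$Z^a=\psi+2c_0\int_t^\infty K_{s-t+\lambda(t)^2}(x-z(t))\,ds,\qquad Z^b=-2c_0\int_t^{t_1}K_{s-t+\lambda(s)^2}(x-z(s))\,ds.$$
The tails in $Z^a$ cancel, and $Z^a=\lambda^{-4}F((x-z)/\lambda)$ with $|F|+\langle x\rangle|\nabla F|\lesssim\langle x\rangle^{-6}$. Therefore
$$|\langle g,Z^a\rangle|\lesssim\|g\|,\qquad|\langle g,\partial_tZ^a\rangle|\lesssim D^2.$$
Direct computation gives $(\partial_t+\Delta)Z=\partial_tZ^a-f'(W)\psi$.

Put $\theta=s-t+\lambda(t)^2$. By (4.1), the two kernels above are $O(\theta^{-3}e^{-cr^2/\theta})$, and their difference is $O(D^*\theta^{-5/2}e^{-cr^2/\theta})$. With $R^2=t_1-t+\lambda(t)^2$, it follows that
$$|Z|\lesssim r^{-4},\qquad|Z-\psi|\lesssim D^*(\lambda+r)^{-3}+(R+r)^{-4}.$$

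We have $|W_t|\lesssim D\lambda(\lambda+r)^{-4}$ and $f'(W)\lesssim\lambda^2(\lambda+r)^{-4}$. Using Cauchy–Schwarz for the term containing $g$, we obtain
$$\begin{aligned}\frac d{dt}\langle g,Z\rangle&=-\langle W_t,\psi\rangle+\langle f'(W)g-W_t,Z-\psi\rangle+O(D^2)\\&=\|\Lambda Q\|_2^2\,\frac{\lambda_t}\lambda+O\big(D^2+DD^*+D\lambda R^{-2}\big).\end{aligned}$$
By (4.1), $\lambda R^{-2}\lesssim D^*+\lambda(t_1)/(t_1-t+\lambda(t_1)^2)$. This is bounded in $L^2(t_0,t_1)$ uniformly in $t_0,t_1$.

In the variable $|x|^2/24$, the integrals $c_0$ and $\|\Lambda Q\|_2^2$ are Beta integrals in the ratio $\frac13:\frac8{15}$. So $2c_0/\|\Lambda Q\|_2^2=\frac54$. Integrating in time and using $Z^b(t_1)=0$, we get
$$\log\frac{\lambda(t_1)}{\lambda(t_0)}=\frac54\int_{t_0}^{t_1}\big[e^{(s-t_0+\lambda(s)^2)\Delta}g(t_0)\big](z(s))\,ds+O\big(\|g(t_0)\|+\|g(t_1)\|+\|D\|_{L^2(t_0,T)}\big).\tag{4.2}$$
For fixed $t_0$ the integrand is bounded, because $s-t_0+\lambda(s)^2\gtrsim\lambda(t_0)^2$. Hence $\lambda$ cannot tend to $0$ in finite time, and $T=\infty$.

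Let $v=g(t_0)$. For large $s$, heat kernel bounds and $\lambda=o(\sqrt s)$ show that the integrand differs from $(e^{s\Delta}v)(0)$ by at most
$$C_{t_0}\,\frac{1+\lambda(s)+|z(s)|}s\,\|\Delta e^{s\Delta/2}v\|_2.$$
Both factors are square integrable at infinity, the first by Hardy's inequality. Moreover $v-u_0\in L^2$, so $|e^{s\Delta}(v-u_0)|\le C_{t_0}s^{-3/2}$.

Thus, as $t_1\to\infty$, the function $\log\lambda(t_1)-\frac54\int_1^{t_1}(e^{s\Delta}u_0)(0)\,ds$ is a convergent term plus the error in (4.2). That error is arbitrarily small for large $t_0$. This proves Theorem A(3c).

For $d\ge7$, trapped solutions are global by [CMR1] and Proposition 3.3. The sign change in Theorem A(3b) follows from Theorem B(3). It remains to prove Theorem B.

## 5. A frequency function for one-bubble blow-up

From now on $d\in\{3,4,5\}$, and $u$ satisfies (1.1) with $z_*=0$. All estimates are for large $\sigma$, and a prime denotes $d/d\sigma$.

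### 5.1. Self-similar variables

Put $\tau=T-t=e^{-\sigma}$ and $w(\sigma,y)=\tau^{\alpha/2}u(t,\sqrt\tau y)$. Then
$$w_\sigma=-Lw+f(w),\qquad L=-\Delta+\tfrac12\Lambda.$$
The operator $L$ is self-adjoint for $(v_1,v_2)_\rho=\int v_1v_2\rho$, where $\rho=e^{-|y|^2/4}$. Define
$$n=\|w\|_\rho,\qquad D=\|w_\sigma\|_\rho,\qquad J=\int\Big(\frac{|\nabla w|^2}2+\frac\alpha4w^2-\frac{|w|^{p+1}}{p+1}\Big)\rho-E(Q).$$
We have $J'=-D^2$, and (1.1) gives $n\to0$ and $J\to0$. Hence $J(\sigma)=\int_\sigma^\infty D^2$.

By (1.1) and (F5), applied on parabolic cylinders of radius comparable to $r\sqrt\tau$,
$$\sup_{|y|\ge r}|w|\to0\ \text{ for each }r>0,\qquad\sup_{|y|=1}|w(\sigma)|\lesssim\sup_{[\sigma-1,\sigma]}n.\tag{5.1}$$
Let $q(\sigma)=\sup_{|y|\ge1}|w|^{p-1}$.

The function $U=\chi w$ satisfies $\|U-Q_{\lambda/\sqrt\tau,z/\sqrt\tau}\|\to0$. Decompose it by (F4):
$$U=W+h,\qquad W=Q_{\varepsilon,\zeta},\qquad\varepsilon\sim\lambda/\sqrt\tau,\qquad\varepsilon+|\zeta|+\|h\|\to0.$$
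Thus $w=W+h$ on $B_1$, and $h=-W$ outside $B_2$. Looking at $B_\varepsilon(\zeta)$ and at $\{|y|>2\}$, and using Lemma 2.1, we get
$$\varepsilon\lesssim n,\qquad\varepsilon^\alpha\lesssim\min(\|h\|,[h]),\qquad|\varepsilon'|+|\zeta'|\lesssim D.\tag{5.2}$$

Set $\Gamma=D+\|w\|_{L^2(1/2<|y|<1)}$.

**Lemma 5.1.** *We have*
$$n+|\zeta|+[h]+\|h\|_{H^2(B_1)}+\|\Lambda U\|_2+\|\Delta U+f(U)\|_2+\|w\|_{H^1_\rho(|y|>1)}\lesssim\Gamma.$$

*Proof.* Multiply the equation by $(1-\chi_{r/2})^2w\rho$ and use (5.1). For fixed $0<r\le1$ this gives
$$\|w\|_{H^1_\rho(|y|>r)}\lesssim_rD+\|w\|_{L^2(r/2<|y|<r)}.\tag{5.3}$$
Next, $w_\sigma+\frac12\Lambda w=\Delta w+f(w)$, and the Pohozaev identity reads
$$(\Delta w+f(w))\Lambda w=\operatorname{div}\Big(\Lambda w\,\nabla w-y\Big(\frac{|\nabla w|^2}2-\frac{|w|^{p+1}}{p+1}\Big)\Big).$$
By (5.1) and (5.3), $\int\chi_2(w_\sigma+\frac12\Lambda w)\Lambda w=O(\Gamma^2)$. Hence $\|\Lambda w\|_{L^2(B_2)}\lesssim\Gamma$.

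Together with (5.3), this bounds $\|\Lambda U\|_2$ and $\|\Delta U+f(U)\|_2$. Lemma 2.1 then bounds $[h]$. The identity $\langle\Lambda U,U\rangle=-\|U\|_2^2$ bounds $n$. On $B_\varepsilon(\zeta)$,
$$\|\zeta\cdot\nabla U\|_{L^2}\gtrsim|\zeta|,\qquad\|\Lambda U-\zeta\cdot\nabla U\|_{L^2}\lesssim\varepsilon,$$
which bounds $|\zeta|$. Finally, by Poincaré's inequality and (5.2),
$$\|h\|_{H^2(B_3)}\lesssim\|\Delta h\|_2+\|h\|_{L^2(B_3\setminus B_2)}\lesssim[h].\qquad∎$$

### 5.2. The limiting modes

Put $\nu_m=(\alpha+m)/2$.

For $d=4,5$ and $m\ge0$, let $V_m$ be the eigenspace of $L$ for $\nu_m$. It consists of Hermite polynomials of degree $m$. It has a nonzero radial element only when $m$ is even. That element is a Laguerre polynomial in $|y|^2/4$ and does not vanish at $0$.

For $d=3$ we replace the radial modes. For odd $m\ge-1$ let $\varphi_m=\mathsf H_{m+1}(|y|)/|y|$, where $\mathsf H_j$ is the one-dimensional Hermite polynomial for the weight $e^{-r^2/4}$. Then $L\varphi_m=\nu_m\varphi_m$ away from $0$, and $\mathsf H_{m+1}(0)\ne0$. Let $V_m$ be spanned by the degree $m$ Hermite polynomials with zero spherical means, together with $\varphi_m$ when $m$ is odd. Note that $V_0=\{0\}$ in this dimension.

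In each dimension $L^2_\rho$ is the orthogonal sum of the $V_m$, and no $\nu_m$ is zero.

**Lemma 5.2.** *Let $\vartheta=(\varepsilon+|\zeta|)^{1/6}+\|h\|+q$. For fixed $\varphi\in V_m$,*
$$(w_\sigma+\nu_mw,\varphi)_\rho=\begin{cases}O(\vartheta\Gamma),&d=3,\\c_0\varepsilon^\alpha\varphi(0)+O(\vartheta\Gamma),&d=4,5.\end{cases}$$
*For $d=4,5$ we also have $\varepsilon^\alpha=o(\Gamma)$.*

*Proof.* If $\varphi$ is a polynomial, the left side equals $(f(w),\varphi)_\rho$. The region $|y|>1$ contributes $O(qn)$. On $B_1$ we have $|f(w)-W^p|\lesssim W^{p-1}|h|+|h|^p$, where
$$\||h|^p\|_2\lesssim\|h\|\,\Gamma,\qquad\int_{B_1}W^{p-1}|h|\lesssim[h]\,\big\|\langle(y-\zeta)/\varepsilon\rangle^{-7/4}\big\|_{L^2(B_1)}\lesssim\varepsilon\Gamma.$$
Also $\int_{B_1}W^p\varphi\rho=\varepsilon^\alpha\big(c_0\varphi(0)+O(\varepsilon+|\zeta|)\big)$. When $d=3$, the polynomials in $V_m$ vanish at $0$. This settles the polynomial case.

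Now let $d=3$ and $\varphi=\varphi_m$. Put $r=(\varepsilon+|\zeta|)^{1/3}$ and $\tilde\varphi=(1-\chi_r)\varphi$. Replacing $\varphi$ by $\tilde\varphi$ costs $O(r^{1/2}\Gamma)$, and
$$(w_\sigma+\nu_mw,\tilde\varphi)_\rho=(f(w),\tilde\varphi)_\rho-(w,\Xi)_\rho,\qquad\Xi=(L-\nu_m)\tilde\varphi.$$
The first term is $O(qn+\|h\|\Gamma+\varepsilon^{5/2}r^{-3})=O(\vartheta\Gamma)$.

The function $\Xi$ is $O(r^{-3})$ and is supported in $r\le|y|\le2r$. On this annulus
$$W=\sqrt{3\varepsilon}\,|y|^{-1}(1+O(r^2)),\qquad|h|\lesssim r^{1/2}\Gamma.$$
The second bound holds because the $C^{1/2}$ seminorm of $h$ is $O([h])$, while the mean of $|h|$ on $B_\varepsilon(\zeta)$ is $O(\varepsilon^{1/2}[h])$. By orthogonality of the $\varphi_j$,
$$(|y|^{-1},\Xi)_\rho=(\nu_{-1}-\nu_m)(|y|^{-1},\tilde\varphi)_\rho=O(r).$$
Since $\varepsilon^{1/2}\lesssim\Gamma$, we conclude that $(w,\Xi)_\rho=O(r^{1/2}\Gamma)$.

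For the last claim, $\|W\|_{L^2(B_1)}\lesssim\Gamma$ by Lemma 5.1. When $d\ge4$, $\varepsilon^{-\alpha}\|W\|_{L^2(B_1)}\to\infty$, because $|y|^{2-d}\notin L^2(B_1)$. ∎

**Lemma 5.3.** *We have $\Gamma\lesssim D$ and $\|h\|\lesssim\sqrt J$.*

*Proof.* Suppose $D/\Gamma\to0$ along a sequence. By Lemma 5.1 and (5.3) with $r=\frac12$, a subsequence of $w/\Gamma$ converges weakly in $L^2_\rho$ and strongly in $L^2(\frac12<|y|<1)$. The limit is nonzero. By Lemma 5.2 and $\nu_m\neq0$, it is orthogonal to every $V_m$. This is a contradiction.

Lemma 2.1 now gives $|(\|h\|^2)'|\lesssim D^2$. Integrate from $\sigma$ to $\infty$. ∎

In particular $D\gtrsim n>0$ and $J>0$.

### 5.3. The sharp inequality

**Proposition 5.4.** *For some $c>0$, we have $n+\varepsilon+|\zeta|\lesssim\sqrt J\lesssim e^{-c\sigma}$ and $q\lesssim e^{-c\sigma}$. Moreover,*
$$2J\le(1+C\sqrt J)\,nD+Cqn^2.\tag{5.4}$$

*Proof.* Testing the equation with $w\rho$ and using $E(Q)=\frac1d\int Q^{p+1}$ gives
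$$2J=-(w_\sigma,w)_\rho+\frac2d\Big(\int|w|^{p+1}\rho-\int W^{p+1}\Big).$$
We have $\int|w|^{p+1}\rho\le\int|U|^{p+1}+qn^2$ and $\frac2d(p+1)=p-1$. Taylor expansion gives
$$2J\le-(w_\sigma,w)_\rho+(p-1)\int W^ph+C\mathcal R+qn^2,\qquad\mathcal R=\int W^{p-1}h^2+|h|^{p+1}.$$
By Cauchy–Schwarz and the Hardy and Sobolev inequalities,
$$\mathcal R\lesssim\varepsilon[h]\,\|h\|+\|h\|^{p+1}\lesssim\sqrt J\,(nD+J).$$

To treat the linear term, introduce
$$\Psi=Q+\alpha^{-1}\Lambda Q=2Q^{d/(d-2)}.$$
It has three properties:
$$H\Psi=-(p-1)Q^p,\qquad\langle\Lambda Q,\Psi\rangle<0,\qquad\|\Psi\|_2^2<2\langle Q,\Psi\rangle.\tag{5.5}$$
The first follows from $H\Lambda Q=0$. The second follows from $\langle\Lambda Q,Q^s\rangle=(\alpha-\frac d{s+1})\int Q^{s+1}$ with $s=\frac d{d-2}<p$. The third holds because $0<\Psi<2Q$ away from the origin.

Let $\tilde\Psi=\Psi_{\varepsilon,\zeta}$, so that $\||y|\tilde\Psi\|_2\lesssim\varepsilon(\varepsilon+|\zeta|)$. Since $p\ge2$, we have $\int|\mathcal N(h)|\tilde\Psi\lesssim\mathcal R$. The first property in (5.5) therefore gives
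$$(p-1)\int W^ph=\langle\Delta U+f(U),\tilde\Psi\rangle+O(\mathcal R).$$

The difference between $\Delta U+f(U)$ and $\chi w_\sigma+\frac12\Lambda U$ is supported in $|y|\ge1$ and is $O(D)$ in $L^2$. Also $|\chi-\rho|\lesssim|y|\rho^{1/2}$. Hence
$$\langle\Delta U+f(U),\tilde\Psi\rangle=(w_\sigma,\tilde\Psi)_\rho+\tfrac12\langle\Lambda W,\tilde\Psi\rangle+\tfrac12\langle\Lambda h,\tilde\Psi\rangle+O\big(\varepsilon(\varepsilon+|\zeta|)D\big).$$
By parity, $\langle\Lambda W,\tilde\Psi\rangle=\varepsilon^2\langle\Lambda Q,\Psi\rangle<0$. By Hardy's inequality,
$$|\langle\Lambda h,\tilde\Psi\rangle|\lesssim\|h\|\,\varepsilon(\varepsilon+|\zeta|)\lesssim\sqrt J\,nD.$$
Altogether,
$$2J\le-(w_\sigma,w-\tilde\Psi)_\rho+C(\varepsilon+|\zeta|+\sqrt J)\,nD+CJ^{3/2}+qn^2.$$

The rescaled functions $\varepsilon^\alpha w(\zeta+\varepsilon\,\cdot)$ converge weakly to $Q$ in $L^{p+1}$, and $\Psi$ belongs to the dual space. The third property in (5.5) thus gives
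$$\|w-\tilde\Psi\|_\rho^2=n^2-\varepsilon^2\big(2\langle Q,\Psi\rangle-\|\Psi\|_2^2+o(1)\big)\le n^2.$$
By Cauchy–Schwarz,
$$2J\le\big(1+C(\varepsilon+|\zeta|+\sqrt J)\big)\,nD+Cqn^2.\tag{5.6}$$

In particular $J\lesssim D^2=-J'$. So $J$ decays exponentially, and $D\lesssim-(\sqrt J)'$. Integrating $|n'|+|\varepsilon'|+|\zeta'|\lesssim D$ gives $n+\varepsilon+|\zeta|\lesssim\sqrt J$. This turns (5.6) into (5.4).

Finally, in $|y|>1$ the bounded function $|w|$ is a subsolution of $\partial_\sigma+L-\frac\alpha4$. Its boundary values decay exponentially by (5.1). Comparison with $Ce^{-c\sigma}$, for small $c$, bounds $q$. ∎

Define
$$N=\frac J{n^2},\qquad X=\frac Dn,\qquad\beta=-\frac{n'}n=-\frac{(w_\sigma,w)_\rho}{n^2}.$$
Then $N\gtrsim1$, $X\gtrsim1$ and $|\beta|\le X$.

**Proposition 5.5.** *The quotient $2N$ converges to some $\nu\in(0,\infty)$. The functions $X-2N$ and $X-\beta$ are integrable at infinity.*

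*Proof.* We have the identity
$$(\log N)'=-\frac XN(X-2N)-2(X-\beta).$$
Where $X<2N$, inequality (5.4) gives
$$\frac XN(2N-X)\lesssim\sqrt J\,\frac{X^2}N+q=-2(\sqrt J)'+q.$$
So the positive part of the first term in the identity is integrable. The second term is nonpositive. Since $\log N$ is bounded below, both terms are integrable and $\log N$ converges. Then $X/N\gtrsim1$, which gives $X-2N\in L^1$. ∎

Consequently $J\approx n^2$ and $\|h\|\lesssim n$. Also, uniformly for $s\ge\sigma\to\infty$,
$$n(s)=n(\sigma)\exp\big(-(\nu+o(1))(s-\sigma)+o(1)\big).\tag{5.7}$$
Thus $w$ cannot decay faster than every exponential.

## 6. Proof of Theorem B

### 6.1. An identity for the scale when $d=4,5$

Let $\omega=\frac{6-d}4$, $A(\varepsilon)=\int\chi_{1/4}\psi_\varepsilon^2$ and $M(\varepsilon)=\int_0^\varepsilon l^{\alpha-1}A(l)\,dl$. The formula for $\psi_\varepsilon$ gives
$$\begin{array}{lll}d=5:&A=\|\Lambda Q\|_2^2\,\varepsilon^{-1}+O(1),&M=2\|\Lambda Q\|_2^2\,\varepsilon^{1/2}+O(\varepsilon^{3/2}),\\d=4:&A=128\pi^2|\log\varepsilon|+O(1),&M=128\pi^2\varepsilon|\log\varepsilon|+O(\varepsilon).\end{array}$$
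In both cases $\frac12\varepsilon^\alpha A=\omega M+O(\varepsilon^\alpha)$.

For $\varepsilon\ge0$ define
$$Z_\varepsilon=\chi_{1/4}\psi_\varepsilon,\qquad\tilde Z_\varepsilon=2\nabla\chi_{1/4}\cdot\nabla\psi_\varepsilon+\psi_\varepsilon\Delta\chi_{1/4}+(\tfrac12\Lambda+1-\omega)Z_\varepsilon.$$
Let $Z,\tilde Z$ be their translates by $\zeta$. Both are supported in $B_1$ and are $O(|y-\zeta|^{2-d})$. Since $d<6$, they are bounded in $L^{2d/(d+2)}$.

**Lemma 6.1.** *For $d=4,5$,*
$$M(\varepsilon)=\langle h,Z\rangle+\int_\sigma^\infty e^{-\omega(s-\sigma)}\Big(\langle h,\tilde Z\rangle+O(\varepsilon^\alpha+D^2)\Big)(s)\,ds.\tag{6.1}$$
*Consequently $M(\varepsilon)\lesssim n$, $\varepsilon^\alpha\lesssim n/\sigma$ and $\|W\|_{L^2(B_1)}=o(n)$.*

*Proof.* On $B_1$ we have $(\partial_\sigma+\frac12\Lambda)(W+h)=-H_Wh+\mathcal N(h)$. Test this with $Z$. By parity,
$$\langle(\partial_\sigma+\tfrac12\Lambda)W,Z\rangle=-\tfrac d{d\sigma}M(\varepsilon)+\tfrac12\varepsilon^\alpha A(\varepsilon).$$

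Since $d\le5$, we have $\|h\|_{L^{10}(B_1)}\lesssim\|h\|_{H^2(B_1)}\lesssim D$. Also $|\partial_\sigma Z|+|\zeta\cdot\nabla Z|\lesssim D|y-\zeta|^{1-d}$, and $|y|^{1-d}\in L^{10/9}(B_1)$. So $\langle h,\partial_\sigma Z\rangle$ and $\langle h,\zeta\cdot\nabla Z\rangle$ are $O(D^2)$.

For the nonlinear term, $|\mathcal N(h)|\lesssim(W+|h|)^{p-2}h^2$, and $W+|h|$ is bounded in $L^{p+1}$. Hölder's inequality gives $|\langle\mathcal N(h),Z\rangle|\lesssim D^2\|Z\|_{L^s}$, with $s=\frac{20}{11}$ for $d=4$ and $s=\frac{10}7$ for $d=5$. These norms of $Z$ are bounded.

Integrate by parts and use $H_W\psi_\varepsilon(\cdot-\zeta)=0$. For $\Theta=M(\varepsilon)-\langle h,Z\rangle$ we obtain
$$-\Theta'+\omega\Theta=\langle h,\tilde Z\rangle+O(\varepsilon^\alpha+D^2).$$
Since $\Theta$ is bounded and $\omega>0$, this gives (6.1).

Now $\varepsilon^\alpha\lesssim\|h\|\lesssim\sqrt J$ and $J$ decreases, so $M(\varepsilon)\lesssim\sqrt J\approx n$. The other two claims follow because $|\log\varepsilon|\gtrsim\sigma$ and $\|W\|_{L^2(B_1)}\lesssim\varepsilon|\log\varepsilon|^{1/2}$. ∎

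### 6.2. One eigenspace dominates

**Lemma 6.2.** *Let $d\in\{3,4,5\}$. Then $\nu=\nu_m$ for an integer $m\ge0$, with $m\ge1$ if $d=3$. The orthogonal projection $P(\sigma)$ of $w(\sigma)$ on $V_m$ satisfies $\|w-P\|_\rho=o(n)$.*

*Proof.* We have $\|(w/n)_\sigma\|_\rho^2=X^2-\beta^2\le2X(X-\beta)$. By Proposition 5.5 and Cauchy–Schwarz, the oscillation of $w/n$ in $L^2_\rho$ on $[\sigma,\sigma+1]$ tends to $0$.

Given $\sigma_j\to\infty$, choose $s_j\in[\sigma_j,\sigma_j+1]$ with $X(s_j)\to\nu$ and $\beta(s_j)\to\nu$. At these times $D\lesssim n$ and $\|w_\sigma+\nu w\|_\rho=o(n)$.

The sequence $(w/n)(s_j)$ is precompact in $L^2_\rho$. Outside $B_1$ it is bounded in $H^1_\rho$. Inside $B_1$, $h/n$ is bounded in $H^1$. For $d=4,5$, $W/n\to0$ in $L^2(B_1)$ by Lemma 6.1. For $d=3$, $\varepsilon^{1/2}/n$ is bounded and $\varepsilon^{-1/2}W\to\sqrt3/|y|$ in $L^2(B_1)$.

By Lemma 5.2, any limit is orthogonal to each $V_l$ with $\nu_l\neq\nu$. It has norm one, so $\nu=\nu_m$ for some $m$ and the limit lies in $V_m$. For $d=3$, $m=-1$ is excluded by $\nu>0$, and $V_0=\{0\}$. ∎

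**Lemma 6.3.** *For $d=4,5$,*
$$M(\varepsilon)=-\frac{\alpha c_0}{1+m/2}\,P(\sigma,0)+O(n\sigma^{-1/20}).\tag{6.2}$$

*Proof.* The operator $L^{-2}$ maps $L^2_\rho$ boundedly into $H^4(B_1)\subset L^\infty(B_1)$. By duality,
$$\|L^{-2}f(w)\|_\rho\lesssim\|f(w)\|_{L^1(B_1)}+qn\lesssim\varepsilon^\alpha+\|h\|^p+qn\lesssim n/\sigma.$$
So $v=L^{-2}(w-P)$ satisfies $v'=-Lv+O(n/\sigma)$ in $L^2_\rho$. Integrate its components with eigenvalue at least $\nu+\frac12$ forward in time. Integrate those with eigenvalue at most $\nu-\frac12$ backward from infinity. By (5.7),
$$\|L^{-2}(w-P)\|_\rho\lesssim n/\sigma.\tag{6.3}$$
Similarly $P'=-\nu P+O(n/\sigma)$, and hence
$$P(s)=e^{-\nu(s-\sigma)}P(\sigma)+O\big(n(\sigma)/\sigma\big)\qquad(s\ge\sigma).\tag{6.4}$$

We claim that
$$\langle h,Z\rangle=\langle P,Z_0\rangle+O(n\sigma^{-1/20}),\tag{6.5}$$
and that the same holds for $\tilde Z,\tilde Z_0$. Split both pairings with $\chi_r$, where $r=\sigma^{-1/10}\gg\varepsilon+|\zeta|$. The inner parts are $O(nr^{1/2})$, by Hölder's inequality and $\|h\|\lesssim n$. In the outer part we make three replacements:

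- Replacing $Z$ by $Z_0$ costs $O(ne^{-c\sigma})$.
- Replacing $h$ by $w$ costs $O(\varepsilon^\alpha/r)=O(n/(\sigma r))$.
- Replacing $w$ by $P$ costs $O(r^{-5}n/\sigma)$, by (6.3) and $\|(1-\chi_r)Z_0\|_{H^4}\lesssim r^{-5}$.

This proves (6.5). The proof for $\tilde Z$ is identical.

Inserting (6.4) and (6.5) in (6.1) gives
$$M(\varepsilon)=\langle P,Z_0\rangle+\frac{\langle P,\tilde Z_0\rangle}{\nu+\omega}+O(n\sigma^{-1/20}).$$
Since $\Delta\psi_0=\alpha c_0\delta_{y=0}$ and $LP=\nu P$, integration by parts gives
$$\langle P,\tilde Z_0\rangle=-(\nu+\omega)\langle P,Z_0\rangle-\alpha c_0P(\sigma,0).$$
Finally, $\nu+\omega=1+m/2$. ∎

### 6.3. The rates

Recall that $\|P\|_\rho\sim n$ and $\lambda\sim\varepsilon\sqrt\tau$. The error in Lemma 5.2 is now $O(e^{-c\sigma}Xn)$, and $e^{-c\sigma}X$ is integrable by Proposition 5.5. If $u$ is radial, then its unique concentration point is the origin, and $P$ is radial.

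For $d=5$ we have $\varepsilon^\alpha\lesssim n^3$ by Lemma 6.1. So for both $d=3$ and $d=5$, Lemma 5.2 shows that $\|P'+\nu P\|_\rho/\|P\|_\rho$ is integrable. Hence
$$e^{\nu\sigma}P\to P_\infty\in V_m\setminus\{0\}\qquad(d=3,5).$$

**Dimension five.** By (6.2), $e^{\nu\sigma}\varepsilon^{1/2}\to-c_mP_\infty(0)$ with $c_m>0$. Since $2\nu=m+\frac32$,
$$\lambda/\tau^{m+2}\to c_m^2P_\infty(0)^2.$$
As $m\ge0$, part 1 follows. In the radial case $m=2k-2$ for some $k\ge1$, and $P_\infty(0)\neq0$. This gives part 2.

**Dimension three.** Write $P_\infty=c_*/|y|+F$ with $F\in H^1(B_1)$. On $B_1$ we have $e^{\nu\sigma}(W+h)\to P_\infty$ in $L^2$. Moreover $e^{\nu\sigma}h$ is bounded in $H^1$, $e^{\nu\sigma}\varepsilon^{1/2}$ is bounded, and $\varepsilon^{-1/2}W\to\sqrt3/|y|$ in $L^2$.

Since $1/|y|\notin H^1(B_1)$, every limit point of $e^{\nu\sigma}\sqrt{3\varepsilon}$ equals $c_*$. As $2\nu=m+\frac12$,
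$$\lambda/\tau^{m+1}\to c_*^2/3.$$
As $m\ge1$, part 1 follows. In the radial case $m=2k-1$ for some $k\ge1$, and $c_*\neq0$. This gives part 2.

**Dimension four.** If $m\ge1$, then $\lambda\lesssim n\sqrt\tau=\tau^{1+m/2+o(1)}$, so part 1 holds with limit $0$. It remains to treat the case $m=0$ and the radial case.

In both cases $m=2k-2$ with $k\ge1$, $\nu=k-\frac12$, and $P=b(\sigma)\varphi$. Here $\varphi$ is the normalized Laguerre polynomial
$$\varphi=k^{-1}L^{(1)}_{k-1}(|y|^2/4),\qquad\varphi(0)=1,\qquad\|\varphi\|_\rho^2=16\pi^2/k.$$
We have $|b|\approx n$ and $c_0=32\pi^2$. Formula (6.2) and Lemma 5.2 become
$$\varepsilon|\log\varepsilon|=-\frac b{4k}\big(1+O(\sigma^{-1/20})\big),\qquad b'=-\nu b+2k\varepsilon+O(e^{-c\sigma}X|b|).$$
Therefore
$$(\log|b|)'=-\nu-\frac{1+O(\sigma^{-1/20})}{2|\log\varepsilon|}+O(e^{-c\sigma}X).$$

Since $|\log\varepsilon|\gtrsim\sigma$, we first get $\log|b|=-\nu\sigma+O(\log\sigma)$, and then $|\log\varepsilon|=\nu\sigma+O(\log\sigma)$. Substituting back shows that $(\log|b|)'+\nu+\frac1{2\nu\sigma}$ is integrable. So, for positive constants $C$ and $\ell$,
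$$|b|\sim Ce^{-\nu\sigma}\sigma^{-\frac1{2k-1}},\qquad\lambda\sim\varepsilon\sqrt\tau\sim\ell\,\tau^k|\log\tau|^{-\frac{2k}{2k-1}}.$$
This proves parts 1 and 2.

**Change of sign.** By the maximum principle and (1.1), $u(t_0)\le0$ is impossible. Suppose $u(t_0)\ge0$. Then $u\ge e^{(t-t_0)\Delta}u(t_0)\ge c>0$ near the point $(T,0)$, so $n\gtrsim e^{-\nu_0\sigma}$. By (5.7) and Lemma 6.2, $m=0$ and $d\in\{4,5\}$.

Then $P$ is a positive constant comparable to $n$. The right side of (6.2) is negative for large $\sigma$, while $M(\varepsilon)>0$. This contradiction proves part 3, and completes the proofs of Theorems A and B. ∎

## References

- [A] S. Aryan, *Soliton resolution for the energy-critical nonlinear heat equation in the radial case*, arXiv:2405.06005.
- [BC] H. Brezis, T. Cazenave, *A nonlinear heat equation with singular initial data*, J. Anal. Math. 68 (1996).
- [CMR1] C. Collot, F. Merle, P. Raphaël, *Dynamics near the ground state for the energy critical nonlinear heat equation in large dimensions*, Comm. Math. Phys. 352 (2017).
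- [CMR2] C. Collot, F. Merle, P. Raphaël, *Stability of ODE blow-up for the energy critical semilinear heat equation*, C. R. Math. 355 (2017).
- [dPMW] M. del Pino, M. Musso, J. Wei, *Type II blow-up in the 5-dimensional energy critical heat equation*, arXiv:1808.10637.
- [dPMWZZ] M. del Pino, M. Musso, J. Wei, Q. Zhang, Y. Zhou, *Type II finite time blow-up for the three dimensional energy critical heat equation*, arXiv:2002.05765.
- [FHV] S. Filippas, M. A. Herrero, J. J. L. Velázquez, *Fast blow-up mechanisms for sign-changing solutions of a semilinear parabolic equation with critical nonlinearity*, Proc. R. Soc. Lond. A 456 (2000).
- [FM] A. Friedman, B. McLeod, *Blow-up of positive solutions of semilinear heat equations*, Indiana Univ. Math. J. 34 (1985).
- [GK] Y. Giga, R. V. Kohn, *Asymptotically self-similar blow-up of semilinear heat equations*, Comm. Pure Appl. Math. 38 (1985).
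- [H1] J. Harada, *A higher speed type II blowup for the five dimensional energy critical heat equation*, arXiv:1906.03976.
- [H2] J. Harada, *Dynamics near the ground state for the Sobolev critical Fujita type heat equation in 6D*, arXiv:2412.04049.
- [JK] U. Jeong, T. Kim, *Classification for the 2-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in dimension 6*, arXiv:2609.27683.
- [K] T. Kim, *No bubble trees for the 1-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in low dimensions*, arXiv:2608.22447.
- [KM1] K. Kim, F. Merle, *On classification of global dynamics for energy-critical equivariant harmonic map heat flows and radial nonlinear heat equation*, Comm. Pure Appl. Math. (2025).
- [KM2] K. Kim, F. Merle, *Rigidity results in multi-bubble dynamics for non-radial energy-critical heat equation*, arXiv:2601.12517.
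- [KNS] J. Krieger, K. Nakanishi, W. Schlag, *Center-stable manifold of the ground state in the energy space for the critical wave equation*, arXiv:1303.2400.
- [LSW] T. Li, L. Sun, S. Wang, *A slow blow up solution for the four dimensional energy critical semi linear heat equation*, arXiv:2204.11201.
- [MM] H. Matano, F. Merle, *On nonexistence of type II blowup for a supercritical nonlinear heat equation*, Comm. Pure Appl. Math. 57 (2004).
- [P] C.-C. Poon, *Unique continuation for parabolic equations*, Comm. Partial Differential Equations 21 (1996).
- [S] R. Schweyer, *Type II blow up for the four dimensional energy critical semi linear heat equation*, arXiv:1201.2907.
- [WW] K. Wang, J. Wei, *Refined blowup analysis and nonexistence of type II blowups for an energy critical nonlinear heat equation*, arXiv preprint (2021).
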